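\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Td}{\mathcal T}
\newcommand{\Fu}{\mathcal F^u}
\newcommand{\Fs}{\mathcal F^s}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Optimal Dissipation Enhancement by Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Enhanced dissipation, mixing, Anosov flows.}

\begin{abstract}
We study the dissipation time of a passive scalar advected by an arbitrary smooth, incompressible Anosov flow, in any dimension.
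If the strong stable and unstable foliations are not jointly integrable, the dissipation time is of order $\abs{\ln\nu}$, which is the smallest possible.
Otherwise it is at least a power of $1/\nu$.
We assume no mixing rate, and instead deduce one: in the first case correlations decay at least as fast as $\exp(-c\sqrt t)$, uniformly in the diffusivity $\nu\in[0,1]$.
Both results come from a Poincar\'e inequality for the two foliations, which needs no bunching, contact or transverse smoothness assumption.
\end{abstract}
\maketitle

\section{Introduction.}\label{s:intro}

Stirring stretches a passive scalar into thin filaments, which even a weak diffusion then erases.
A convenient measure of this effect is the \emph{dissipation time} $\tau_d$, the time needed to remove a fixed fraction of the energy from every mean zero initial datum.
Constantin, Kiselev, Ryzhik and Zlato\v s~\cite{CKRZ} characterized the steady flows for which $\tau_d=o(1/\nu)$, where $\nu$ is the diffusivity.
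Feng and Iyer~\cite{FI}, and Coti Zelati, Delgadino and Elgindi~\cite{CDE}, made this quantitative by bounding $\tau_d$ in terms of the mixing rate of the flow.
For exponentially mixing flows the bound in~\cite{CDE} is $C\abs{\ln\nu}^2$.
No smooth flow can do better than $c\abs{\ln\nu}$, and it was left open in~\cite{FI} whether this is ever attained.
It is now known to be attained by certain random flows~\cite{BBPS}, by a time periodic Lipschitz flow~\cite{ELM}, and by contact Anosov flows~\cite{TaoZworski}.

The smooth exponentially mixing flows cited in~\cite{FI} are Anosov flows, and a recent example on the three dimensional torus~\cite{JZ} is also built from one.
For a general Anosov flow, however, no logarithmic bound can be read off from the mixing rate, because that rate is unknown.
Whether mixing Anosov flows mix exponentially is a question that goes back to Bowen and Ruelle~\cite{BR}.
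Assume that the strong stable and unstable foliations are not jointly integrable.
Then the answer is yes under a $C^1$ assumption on these foliations~\cite{Dolgopyat,BW}, for contact flows~\cite{Liverani}, and in dimension three~\cite{Tsujii,TZ}.
In general, the best result we know is Dolgopyat's theorem~\cite{Dolgopyat} that correlations of $C^\infty$ functions decay faster than any power of time.

Here we argue in the opposite direction: we bound the dissipation time directly, and then use it to bound the mixing rate.
For a smooth incompressible Anosov flow in any dimension, we obtain the following.
\begin{enumerate}
\item
If the flow is not jointly integrable, then $\tau_d$ is comparable to $\abs{\ln\nu}$.
If it is jointly integrable, then $\tau_d\ge c\nu^{-\delta}$ for an explicit $\delta>0$ (Theorem~\ref{t:dis}).
This identifies exactly which of these flows dissipate at the optimal rate.
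\item
In the first case correlations are bounded by $C\exp(-c\sqrt t)$, both without diffusion and uniformly in $\nu$ (Theorem~\ref{t:mix}).
\item
Also in the first case, a function that is almost constant along both foliations is almost constant, with a linear estimate in $L^2$ (Theorem~\ref{t:poincare}).
This rests on a bound for the Fourier transform of the temporal distance that is uniform in the frequency (Theorem~\ref{t:cramer}).
\end{enumerate}
We do not prove exponential mixing, so the question of Bowen and Ruelle remains open.

The main difficulty is that the two foliations are only H\"older continuous, and the flow may expand different directions at very different rates.
We use only that each individual leaf is smooth.
If the Fourier bound fails at a frequency $\xi$, we show by induction on scales that the leaves lie within $O(1/\xi)$ of the level sets of a polynomial, on balls whose radius is an arbitrarily small power of $1/\xi$.
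The dynamics turns such an accurate approximation into exact integrability.

\subsection*{Plan of this paper.}
Section~\ref{s:results} contains the definitions, the precise statements, and the sources of the ideas we use.
Section~\ref{s:dis} derives the results on dissipation and mixing from the Poincar\'e inequality, and Section~\ref{s:poincare} derives that inequality from the Fourier bound.
The Fourier bound is proved in Section~\ref{s:cramer}.
Appendix~\ref{s:facts} lists the standard facts about Anosov flows and polynomials, labelled (A1)--(A7), that are used throughout.

\section{Main Results.}\label{s:results}

Let $M$ be a closed, connected, $d$-dimensional Riemannian manifold of volume~$1$.
Let $X$ be a $C^\infty$ divergence free vector field on $M$, which we also view as a derivation, and let $\varphi_t$ be its flow.
We always assume that $X$ is \emph{Anosov}.
That is, $X$ does not vanish, and there is an invariant splitting $TM=E^s\oplus\R X\oplus E^u$ and a constant $\lambda>0$ such that
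\begin{equation}\label{e:anosov}
\norm{D\varphi_t|_{E^s}}+\norm{D\varphi_{-t}|_{E^u}}\le Ce^{-\lambda t}\qquad\text{for all } t\ge0\,.
\end{equation}
We write $\norm{\cdot}$ and $\ip{\cdot,\cdot}$ for the norm and inner product of $L^2(M)$, and $L^2_0$ for the mean zero functions.
The restrictions of $df$ to $E^u$ and $E^s$ are denoted by $\nabla^uf$ and $\nabla^sf$.
Constants $C,c>0$ may change from line to line, and never depend on $\nu$.

\subsection{Joint Integrability.}\label{s:temporal}

Let $\alpha$ be the $1$-form with $\alpha(X)=1$ and kernel $E^s\oplus E^u$.
It is invariant under the flow, and H\"older continuous.

On a small smooth hypersurface transverse to $X$, the weak unstable and weak stable foliations cut out two transverse foliations $\Fu$ and $\Fs$.
Fix a point of the hypersurface, and let $A$ and $B$ be small open balls about it in its $\Fu$ leaf and its $\Fs$ leaf respectively.
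For $a\in A$ and $b\in B$, let $[a,b]$ be the point where the $\Fs$ leaf of $a$ meets the $\Fu$ leaf of $b$.
We call $\Sigma=\{[a,b]\}$ a \emph{product transversal}, and identify it with $A\times B$.
We always take $\Sigma$ small, so that it lies well inside a larger product transversal.

In the coordinates $(z,t)\mapsto\varphi_t(z)$ we have $\alpha=dt+\omega$, where $\omega=\alpha|_\Sigma$.
The strong unstable leaves are the graphs $t=\zeta^u(z)+\mathrm{const}$ over the leaves of $\Fu$.
Here $\zeta^u$ is continuous on $\Sigma$, it is uniformly smooth along $\Fu$, and $d\zeta^u=-\omega$ along $\Fu$.
Define $\zeta^s$ in the same way, and normalize both to vanish at the central point.
With $D=\zeta^u-\zeta^s$, the \emph{temporal distance} is
\begin{equation}\label{e:temporal}
\Td(a,a';b,b')=D(a,b)-D(a',b)-D(a,b')+D(a',b')\,.
\end{equation}
It equals the integral of $\omega$ around the quadrilateral with corners $[a,b]$, $[a',b]$, $[a',b']$, $[a,b']$ and sides in the leaves.
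Thus it measures how far a path along strong unstable and strong stable leaves fails to close up.

\begin{definition}
The field $X$ is \emph{jointly integrable} if $\Td$ vanishes identically on every product transversal.
\end{definition}

The only known jointly integrable Anosov flows are suspensions with constant return time, and these are not mixing.
Plante~\cite{Plante} showed that there are no others in codimension one, and it is conjectured that there are no others at all.

\subsection{Dissipation and Mixing.}

Consider the advection diffusion equation
\begin{equation}\label{e:ad}
\partial_t\theta+X\theta=\nu\Delta\theta\,,
\end{equation}
and let $S_t$ be its solution operator, so that $\theta_t=S_t\theta_0$.
When $\nu=0$ this is the unitary group $U_tf=f\circ\varphi_{-t}$.
As in~\cite{FI}, the dissipation time is
\[
\tau_d=\inf\bigl\{t\ge0 : \norm{S_t}_{L^2_0\to L^2_0}\le 1/e\bigr\}\,.
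\]

\begin{theorem}\label{t:dis}
Let $X$ be a smooth, divergence free, Anosov vector field.
\begin{enumerate}
\item
If $X$ is not jointly integrable, then for all sufficiently small $\nu>0$,
\[
c\abs{\ln\nu}\le\tau_d\le C\abs{\ln\nu}\,.
\]
\item
If $X$ is jointly integrable, then the first Betti number $m$ of $M$ is positive, and for all sufficiently small $\nu>0$,
\[
\tau_d\ge c\,\nu^{-1/(2m+1)}\,.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:mix}
Let $X$ be as in Theorem~\ref{t:dis}.
\begin{enumerate}
\item
If $X$ is not jointly integrable, then for all $\nu\in[0,1]$, $t\ge0$ and mean zero $f,g\in H^1$,
\begin{equation}\label{e:mix}
\abs{\ip{S_tf,g}}\le Ce^{-c\sqrt t}\,\norm f_{H^1}\norm g_{H^1}\,.
\end{equation}
\item
If $X$ is jointly integrable and $\abs{\ip{U_tf,g}}\le h(t)\norm f_{H^1}\norm g_{H^1}$ for all mean zero $f,g\in H^1$, then $h(t)\ge ct^{-2m}$ for all large $t$.
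\end{enumerate}
\end{theorem}

In many cases joint integrability is ruled out by topology alone.

\begin{corollary}\label{c:top}
Suppose that some linear combination of closed orbits of $X$, with positive coefficients, vanishes in $H_1(M;\R)$.
Then $\tau_d$ is comparable to $\abs{\ln\nu}$, and~\eqref{e:mix} holds.
This applies whenever $H_1(M;\R)=0$.
It also applies to every smooth divergence free field that is a time change, or a $C^1$ small perturbation, of the geodesic flow of a closed negatively curved manifold.
\end{corollary}

\begin{remark}[Comparison with earlier bounds]
The only Anosov flows for which we have found the upper bound of Theorem~\ref{t:dis} in the literature are contact flows~\cite{TaoZworski}.
In the other cases where exponential mixing is known, \cite{CDE} gives $\abs{\ln\nu}^2$.
Stretched exponential mixing was proved by Chernov~\cite{Chernov} for three dimensional flows under a uniform non-integrability condition.
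When $\nu=0$, Theorem~\ref{t:mix} is weaker than~\cite{Dolgopyat,Liverani,BW,TZ} in the cases they cover.
Its content is that it needs none of their assumptions on the dimension or the foliations.
\end{remark}

\begin{remark}[Eigenvalues]
Every nonzero eigenvalue of $X-\nu\Delta$ has real part at least $1/\tau_d$.
So in the first case of Theorem~\ref{t:dis} these real parts are at least $c/\abs{\ln\nu}$.
This is the analog, on a closed manifold, of the eigenvalue bound that Feng and Iyer expected for exponentially mixing flows.
\end{remark}

\subsection{A Poincar\'e Inequality.}

The theorems above follow from an inequality that involves neither time nor diffusion.

\begin{theorem}\label{t:poincare}
If $X$ is not jointly integrable, then for all $f_1,f_2\in C^1(M)$,
\begin{equation}\label{e:poincare}
\Bigl\lVert f_1-\int_Mf_1\Bigr\rVert\le C\bigl(\norm{f_1-f_2}+\norm{\nabla^uf_1}+\norm{\nabla^sf_2}\bigr)\,.
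\end{equation}
\end{theorem}

It is essential that two functions are allowed here, and that no derivative falls on their difference.
The proof reduces~\eqref{e:poincare} to the following statement, which says that the law of $\Td$ satisfies what probabilists call Cram\'er's condition.

\begin{theorem}\label{t:cramer}
If $X$ is not jointly integrable, then for every product transversal there is $c>0$ such that
\begin{equation}\label{e:cramer}
\int_{A^2\times B^2}\abs{e^{i\xi\Td}-1}^2\,da\,da'\,db\,db'\ge c\min\{1,\xi^2\}\qquad\text{for all }\xi\in\R\,.
\end{equation}
\end{theorem}

For bounded $\xi$ this follows from continuity of $\Td$.
For large $\xi$ it does not, since a H\"older continuous function can spend most of its time near the lattice $(2\pi/\xi)\mathbb Z$ for a sequence of frequencies.

\begin{remark}[Sources of the method]
Detecting mixing through the temporal distance is the approach of Chernov~\cite{Chernov} and Dolgopyat~\cite{Dolgopyat}.
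The alternative between polynomial and rough behaviour of one bundle along the leaves of the other is the organizing idea of Tsujii~\cite{Tsujii} and Tsujii and Zhang~\cite{TZ} in dimension three, where it is expressed through normal forms.
Fitting polynomials to a function that is regular along two foliations is the method of Journ\'e~\cite{Journe}, and gaining regularity along leaves from contraction is standard (see~\cite{LMM}).
Comparing a slowly dissipating solution with an inviscid one is the strategy of~\cite{CKRZ,FI,CDE}, and our use of~\eqref{e:poincare} is a quantitative form of Hopf's argument.
The two main new steps are Lemmas~\ref{l:compare} and~\ref{l:poly}.
\end{remark}

\section{Dissipation Enhancement and Mixing.}\label{s:dis}

In this section we assume Theorem~\ref{t:poincare}, and prove Theorems~\ref{t:dis} and~\ref{t:mix}.
Let $\beta\in(0,1/2]$ be a H\"older exponent for the invariant bundles.
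Choose $\Lambda\ge1$ so that pushing forward by $\varphi_t$ increases the $C^0$ and $C^2$ norms of vector fields by at most a factor $Ce^{\Lambda\abs t}$, and set
\[
t_\nu=1+\frac{\beta}{16\Lambda}\abs{\ln\nu}\,.
\]
We use three standard estimates for~\eqref{e:ad}, valid for $0<\nu\le1$:
\begin{gather}
\norm{\theta_s}^2-\norm{\theta_t}^2=2\nu\int_s^t\norm{\nabla\theta_r}^2\,dr\,,\label{e:energy}\\
\norm{\theta_t}_{H^k}\le C_k\,\nu^{-k/2}\norm{\theta_0}\qquad\text{for }t\ge1\,,\label{e:smooth}\\
\norm{S_tf-U_tf}\le C\sqrt\nu\,e^{\Lambda t}\norm{\nabla f}\,.\label{e:short}
\end{gather}
For~\eqref{e:smooth}, note that $N_i=\norm{(-\Delta)^{i/2}\theta}^2$ satisfies $\partial_tN_i+2\nu N_{i+1}\le CN_i$.
Hence $\sum_{i\le k}(\nu t/k)^iN_i$ grows by at most a constant factor on $[0,1]$.
For~\eqref{e:short}, the energy estimate for the difference gives $\partial_t\norm{S_tf-U_tf}^2\le\nu\norm{\nabla U_tf}^2$, as in~\cite{FI}.

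\subsection{The Non-integrable Case.}

The bound~\eqref{e:short} is useless after a small multiple of $\abs{\ln\nu}$.
The next lemma replaces it by a weak bound with no exponential growth.
It holds for every Anosov field.

\begin{lemma}\label{l:compare}
Let $\nu$ be sufficiently small, $\norm{\theta_0}\le1$ and $t_\nu\le t_1\le t_2$.
Then for every $\psi\in C^1(M)$,
\begin{multline}\label{e:compare}
\abs{\ip{\theta_{t_2}-U_{t_2-t_1}\theta_{t_1},\psi}}\le C\nu^c(t_2-t_1)\norm\psi\\
+C\sqrt{\nu(t_2-t_1)}\,\bigl(\norm{\theta_{t_1}}^2-\norm{\theta_{t_2}}^2\bigr)^{1/2}\norm{\nabla\psi}\,.
\end{multline}
\end{lemma}

We first show how the lemma is used, and prove it afterwards.

\begin{proof}[Proof of Theorem~\ref{t:dis}(1)]
The lower bound follows by applying~\eqref{e:short} to a fixed smooth mean zero function.

For the upper bound let $T=\max\{1,1/\lambda\}\abs{\ln\nu}$, so that $T\ge t_\nu$ for small $\nu$.
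Take $\theta_0\in L^2_0$ with $\norm{\theta_0}=1$, and let $\epsilon=1-\norm{\theta_{4T}}^2$.
By~\eqref{e:energy} there is $t\in[3T,4T]$ with $\nu\norm{\nabla\theta_t}^2\le\epsilon/T$.
Apply Lemma~\ref{l:compare} with $t_1=T$, $t_2=t$ and $\psi=\theta_t$ to get
\[
\abs{\ip{\theta_t-U_{t-T}\theta_T,\theta_t}}\le C\nu^cT+C\sqrt{\nu T\epsilon}\,\sqrt{\frac{\epsilon}{\nu T}}=C\nu^cT+C\epsilon\,.
\]
Since $U_{t-T}$ is unitary, it follows that
\[
\norm{\theta_t-U_{t-T}\theta_T}^2=\norm{\theta_T}^2-\norm{\theta_t}^2+2\ip{\theta_t-U_{t-T}\theta_T,\theta_t}\le C\epsilon+C\nu^cT\,.
\]

Now transport both functions to time $2T$, by setting
\[
f_1=U_T\theta_T=\theta_T\circ\varphi_{-T}\,,\qquad f_2=U_{2T-t}\theta_t=\theta_t\circ\varphi_{t-2T}\,.
\]
Then $\norm{f_1-f_2}^2\le C\epsilon+C\nu^cT$.
Since $t-2T\ge T$, \eqref{e:anosov} and~\eqref{e:smooth} give
\[
\norm{\nabla^uf_1}+\norm{\nabla^sf_2}\le Ce^{-\lambda T}\nu^{-1/2}\le C\nu^{1/2}\,.
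\]
Theorem~\ref{t:poincare} therefore yields
\[
1-\epsilon\le\norm{f_1}^2\le C\epsilon+C\nu^cT+C\nu\,.
\]
For small $\nu$ this forces $\epsilon\ge c$.
Thus $S_{4T}$ contracts $L^2_0$ by a fixed factor, and iterating gives
\begin{equation}\label{e:decay}
\norm{S_t}_{L^2_0\to L^2_0}\le C\exp\Bigl(-\frac{ct}{\abs{\ln\nu}}\Bigr)\,.
\end{equation}
In particular $\tau_d\le C\abs{\ln\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mix}(1)]
We may assume that $f,g$ are smooth, with unit $H^1$ norm.
For small $\nu>0$ we claim that
\begin{equation}\label{e:stable}
\abs{\ip{S_tf-U_tf,g}}\le C\nu^c(1+t)\qquad\text{for all }t\ge0\,.
\end{equation}
For $t\le t_\nu$ this follows from~\eqref{e:short}, because $e^{\Lambda t_\nu}\le C\nu^{-1/32}$.
For $t\ge t_\nu$ write
\[
S_tf-U_tf=\bigl(S_tf-U_{t-t_\nu}S_{t_\nu}f\bigr)+U_{t-t_\nu}\bigl(S_{t_\nu}f-U_{t_\nu}f\bigr)\,,
\]
and use Lemma~\ref{l:compare} for the first term and~\eqref{e:short} for the second.

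Combining~\eqref{e:decay} and~\eqref{e:stable},
\[
\abs{\ip{U_tf,g}}\le C\nu^c(1+t)+Ce^{-ct/\abs{\ln\nu}}\,.
\]
The left side does not depend on $\nu$.
Choosing $\nu=e^{-\sqrt t}$ for large $t$ proves~\eqref{e:mix} for the inviscid equation.

For small $\nu>0$, \eqref{e:mix} follows from~\eqref{e:decay} if $t\ge\abs{\ln\nu}^2$.
If $t\le\abs{\ln\nu}^2$, then $\nu\le e^{-\sqrt t}$, and it follows from~\eqref{e:stable} and the inviscid case.
For $\nu$ bounded away from zero, \eqref{e:energy} gives exponential decay.
\end{proof}

The reason behind Lemma~\ref{l:compare} is that a viscous solution is smoother along $E^u$ than~\eqref{e:smooth} suggests.

\begin{lemma}\label{l:hessian}
If $\nu$ is sufficiently small, $\norm{\theta_0}\le1$ and $t\ge t_\nu$, then
\[
\bigl\lVert\nabla^2\theta_t|_{E^u\times TM}\bigr\rVert\le C\nu^{c-1}\,.
\]
\end{lemma}

\begin{proof}
The bundle $E^u$ is spanned by finitely many H\"older sections, so it suffices to bound $\nabla^2\theta_t(Y^0,\cdot)$ for one such section $Y^0$.
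Let $\delta=\nu^{1/8}$, and let $Y$ be a mollification of $Y^0$ at scale $\delta$.
Then $\abs{Y-Y^0}\le C\delta^\beta$ and $\norm Y_{C^k}\le C\delta^{-k}$.

Put $t_*=t_\nu-1$, so that $e^{\Lambda t_*}=\delta^{-\beta/2}$.
For $s\in[t-t_*,t]$ let $Y_s=(\varphi_{s-t})_*Y$.
This vector field commutes with $\partial_s+X$, so $w_s=Y_s\theta_s$ satisfies
\[
\partial_sw+Xw-\nu\Delta w=\nu[Y_s,\Delta]\theta_s\,.
\]
By~\eqref{e:smooth}, the right side has $L^2$ norm at most
\[
C\nu\norm{Y_s}_{C^2}\norm{\theta_s}_{H^2}\le C\delta^{-2}e^{\Lambda t_*}\le C\nu^{-9/32}\,.
\]
By~\eqref{e:anosov} we also have $\abs{Y_{t-t_*}}\le Ce^{-\lambda t_*}+C\delta^\beta e^{\Lambda t_*}\le C\nu^c$.
Duhamel's formula now gives
\[
\norm{Y\theta_t}\le C\nu^{c-1/2}+Ct_*\nu^{-9/32}\le C\nu^{c-1/2}\,.
\]
On the other hand, $\norm{Y\theta_t}_{H^2}\le C\nu^{-3/2}$ by~\eqref{e:smooth}.
Interpolating, $\norm{\nabla(Y\theta_t)}\le C\nu^{c/2-1}$.
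Finally, $\nabla^2\theta_t(Y^0,\cdot)$ differs from $\nabla(Y\theta_t)$ by at most $C\delta^{-1}\abs{\nabla\theta_t}+C\delta^\beta\abs{\nabla^2\theta_t}$, whose $L^2$ norm is at most $C\nu^{c-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:compare}]
Let $E^{cs}=E^s\oplus\R X$.
Let $\pi$ be the projection onto $E^{cs}$ along $E^u$, and let $\tilde\pi$ be its mollification at scale $\delta=\nu^{1/8}$.
Let $\varpi$ be the orthogonal projection onto $E^{cs}$.
Unlike $\pi$, it is uniformly smooth along weak stable leaves.

Fix $s\ge t_\nu$, write $\theta=\theta_s$, and regard $\mathcal H=\nabla^2\theta$ as an endomorphism of $TM$.
The vector field $V=\varpi\tilde\pi\nabla\theta$ is tangent to the weak stable leaves, and is $C^1$ along them.
By~(A2) we may integrate by parts along these leaves.
Since $\varpi\pi=\pi$, the resulting divergence is
\begin{align*}
\dv V&=\tr(\varpi\tilde\pi\mathcal H\varpi)+O(\delta^{-1}\abs{\nabla\theta})\\
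&=\tr(\pi\mathcal H)+O\bigl(\delta^\beta\abs{\mathcal H}+\delta^{-1}\abs{\nabla\theta}\bigr)\,.
\end{align*}
Moreover $\Delta\theta-\tr(\pi\mathcal H)=\tr(\mathcal H(I-\pi))$, and the range of $I-\pi$ is $E^u$.
So Lemma~\ref{l:hessian} and~\eqref{e:smooth} give $\norm{\Delta\theta-\dv V}\le C\nu^{c-1}$.
Hence, for every $\phi\in C^1(M)$,
\begin{equation}\label{e:lap}
\nu\abs{\ip{\Delta\theta_s,\phi}}\le C\nu^c\norm\phi+C\nu\norm{\nabla\theta_s}\bigl(\norm{\nabla^s\phi}+\norm{X\phi}\bigr)\,.
\end{equation}

Now let $\psi_s=\psi\circ\varphi_{t_2-s}$ for $s\in[t_1,t_2]$.
Then $\partial_s\ip{\theta_s,\psi_s}=\nu\ip{\Delta\theta_s,\psi_s}$, and by~\eqref{e:anosov},
\[
\norm{\nabla^s\psi_s}+\norm{X\psi_s}\le C\norm{\nabla\psi}\,.
\]
Apply~\eqref{e:lap} with $\phi=\psi_s$ and integrate in $s$.
The Cauchy--Schwarz inequality and~\eqref{e:energy} give~\eqref{e:compare}.
\end{proof}

\subsection{The Integrable Case.}

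\begin{proof}[Proof of Theorems~\ref{t:dis}(2) and~\ref{t:mix}(2)]
If $\Td\equiv0$ on $\Sigma$, then $D(a,b)=D_1(a)+D_2(b)$.
The function $\zeta^u-D_2=\zeta^s+D_1$ has derivative $-\omega$ along both foliations.
Nearby points are joined by two leaf segments of length comparable to their distance, so this function is $C^1$ with differential $-\omega$.
Thus $\alpha$ is locally exact, and we can write
\[
\alpha=d\phi+\sum_{i=1}^mp_i\eta_i\,,
\]
where $\phi\in C^1(M)$, $p_i\in\R$, and the $\eta_i$ are smooth closed forms with integer periods.
Since $\alpha(X)=1$, the form $\alpha$ is not exact, and so $m\ge1$.

Let $Q$ be a large integer.
By Dirichlet's theorem there are integers $n_i$ and $1\le n\le Q^m$ with $\abs{np_i-n_i}\le1/Q$ for all $i$.
The function $F=\exp\bigl(2\pi i(n\phi+\sum n_i\int\eta_i)\bigr)$ is well defined and $C^1$, and satisfies
\[
\abs F=1\,,\qquad\abs{XF-2\pi inF}\le\frac CQ\,,\qquad\abs{\nabla F}\le CQ^m\,.
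\]
As $\int XF=0$, we also have $\abs{\int F}\le C/Q$.
Let $\theta_t=S_tF$.
By~\eqref{e:ad},
\[
\bigl|\partial_t\bigl(e^{2\pi int}\ip{\theta_t,F}\bigr)\bigr|\le\frac CQ+C\nu Q^m\norm{\nabla\theta_t}\,,
\]
and hence, by~\eqref{e:energy},
\[
\abs{\ip{S_tF,F}}\ge1-\frac{Ct}Q-CQ^m\sqrt{\nu t}\,.
\]
Subtracting the mean of $F$ changes the left side by at most $C/Q^2$.

If $Q$ is comparable to $\nu^{-1/(2m+1)}$ and $t\le cQ$, the right side is at least $3/4$.
This gives the lower bound on $\tau_d$.
If instead $\nu=0$ and $Q$ is a large multiple of $t$, the right side is again at least $3/4$, while $\norm F_{H^1}\le Ct^m$.
This gives the lower bound on $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:top}]
If $X$ is jointly integrable, we have just seen that $\alpha$ defines a cohomology class.
Its value on a closed orbit is the period, which is positive.
This contradicts the hypothesis, so the first parts of Theorems~\ref{t:dis} and~\ref{t:mix} apply.

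The hypothesis holds if $H_1(M;\R)=0$, since Anosov flows have closed orbits.
For a geodesic flow in negative curvature, a closed geodesic and its reverse give orbits with opposite real homology classes.
These two orbits persist under time changes and $C^1$ small perturbations.
\end{proof}

\section{The Poincar\'e Inequality.}\label{s:poincare}

The idea is that going around a quadrilateral shows that $f_1$ is almost invariant under the flow for the random time $\Td$.
Theorem~\ref{t:cramer} converts this into almost invariance for all bounded times.

\begin{proof}[Proof of Theorem~\ref{t:poincare}, assuming Theorem~\ref{t:cramer}]
Subtracting a constant from both functions, we may assume that $\int f_1=0$.
Let
\[
\mathcal R=\norm{f_1-f_2}+\norm{\nabla^uf_1}+\norm{\nabla^sf_2}\,.
\]
Fix a product transversal on which $\abs{\zeta^u},\abs{\zeta^s}\le1/10$, and let $F(a,b,t)=f_1(\varphi_t[a,b])$.
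By~(A2), the measure $da\,db\,dt$ is comparable to the volume.

Consider functions of $t$ and of finitely many variables in $A$ and $B$.
We write $F_1\approx F_2$ if, for every bounded interval of $t$, the $L^2$ norm of $F_1-F_2$ over that interval and all the other variables is at most $C\mathcal R$.
Here $C$ may depend on the interval.
This relation is transitive, and it survives a shift of $t$ by a bounded function of the other variables.

For fixed $b$ and $t$, the points $\varphi_{t+\zeta^u(a,b)}[a,b]$ lie in one strong unstable leaf.
The usual Poincar\'e inequality on a leaf ball containing them shows that $F(a,b,t+\zeta^u(a,b))\approx G(b,t)$, where $G$ is the average of the left side over $a$.
The same argument for $f_2$ on strong stable leaves gives a function $H(a,t)$ such that
\begin{equation}\label{e:GH}
F(a,b,t)\approx G\bigl(b,t-\zeta^u(a,b)\bigr)\approx H\bigl(a,t-\zeta^s(a,b)\bigr)\,.
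\end{equation}
In particular $G(b,t)\approx H(a,t+D(a,b))$.
Using this at the corners $(a,b)$, $(a,b')$, $(a',b')$, $(a',b)$ in turn, we obtain
\[
G(b,t)\approx G\bigl(b,t+\Td(a,a';b,b')\bigr)\,.
\]
Let $a'',b''$ be two further variables.
By~\eqref{e:GH} we have $F(a'',b'',t)\approx G(b,t+s)$, where $s=-\zeta^s(a'',b'')-D(a'',b)$.
Consequently
\begin{equation}\label{e:loop}
F(a'',b'',t)\approx F\bigl(a'',b'',t+\Td(a,a';b,b')\bigr)\,,
\end{equation}
and now the shift is independent of the base point $(a'',b'')$.

Let $L\ge12$, and let $\chi(t)$ be a cutoff supported in $[-L,L]$, equal to $1$ on $[-L/2,L/2]$, with $\abs{\chi'}\le2/L$.
Since the flow preserves volume, the integral of $\abs F^2$ over $\abs t\le L+1$ is at most $CL\norm{f_1}^2$, with $C$ independent of $L$.
Let $\mathbf E$ denote the average over the arguments of $\Td$.
Then~\eqref{e:loop} implies
\[
\mathbf E\,\bigl\lVert(\chi F)(\cdot,\cdot,\cdot+\Td)-\chi F\bigr\rVert^2_{L^2(\Sigma\times\R)}\le\mathcal K^2\,,\qquad\text{where }\mathcal K^2=C_L\mathcal R^2+\frac CL\norm{f_1}^2\,.
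\]
Take the Fourier transform in $t$.
By~\eqref{e:cramer}, for $\abs s\le4$ we have $\abs{e^{i\xi s}-1}^2\le C\,\mathbf E\abs{e^{i\xi\Td}-1}^2$.
Therefore
\[
\norm{F(\cdot,\cdot,\cdot+s)-F}_{L^2(\Sigma\times[-2,2])}\le C\mathcal K\qquad\text{for all }\abs s\le4\,.
\]
So on $\Sigma\times[-2,2]$ the function $F$ is within $C\mathcal K$, in $L^2$, of its time average $\bar F(a,b)$.
By~\eqref{e:GH}, $\bar F$ is within $C\mathcal K$ of a function of $b$ alone, and also of a function of $a$ alone.
Hence it is within $C\mathcal K$ of a constant.

Cover the connected manifold $M$ by finitely many of the open sets $\{\varphi_t(z):z\in\Sigma,\ \abs t<1\}$.
Comparing the constants on overlapping sets gives
\[
\norm{f_1}^2\le C_L\mathcal R^2+\frac CL\norm{f_1}^2\,,
\]
with $C$ independent of $L$.
Choosing $L$ large proves~\eqref{e:poincare}.
\end{proof}

\section{The Temporal Distance at High Frequencies.}\label{s:cramer}

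We now prove Theorem~\ref{t:cramer}.
Fix a product transversal $\Sigma$, and identify it with an open subset of $\R^{d-1}$ by a smooth chart.

\begin{definition}
Given $K\ge2$, we say that $\omega$ is \emph{$K$-approximable} if the following holds for every nonempty open set $O\Subset\Sigma$.
There are balls $B_n=B(z_n,r_n)$ with $z_n\in O$ and $r_n\to0$, and polynomials $\vartheta_n$ of bounded degree, such that
\begin{enumerate}
\item for each $j\ge1$ we have $\abs{\nabla^j\vartheta_n}\le C_jr_n^{-j}$ on $B_n$, and
\item $\abs{\omega-d\vartheta_n}\le r_n^K$ outside a subset of $B_n$ whose relative measure tends to $0$.
\end{enumerate}
The degree and the constants $C_j$ may depend on $K$ and $O$, but not on $n$.
\end{definition}

The proof has two halves.
The first uses only that the leaves are smooth, and the second uses the dynamics.

\begin{lemma}\label{l:poly}
Suppose that $\int\abs{e^{i\xi_n\Td}-1}^2\to0$ along a sequence $\xi_n\to\infty$.
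Then $\omega$ is $K$-approximable for every $K$.
\end{lemma}

\begin{lemma}\label{l:rigid}
There is a constant $K$, depending only on $X$, such that if $\omega$ is $K$-approximable then $X$ is jointly integrable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:cramer}]
Let $I(\xi)$ be the left side of~\eqref{e:cramer}.
It is even and continuous, and the two lemmas show that $\liminf_{\xi\to\infty}I(\xi)>0$.
In particular $\Td$ is not identically zero.
As $\Td$ is continuous on a connected set and vanishes when $a=a'$, it follows that $I(\xi)>0$ for all $\xi\ne0$.
Finally $I(\xi)/\xi^2\to\int\Td^2>0$ as $\xi\to0$.
\end{proof}

\subsection{Polynomial Phases.}

\begin{proof}[Proof of Lemma~\ref{l:poly}]
Fix $K$ and $O$.
Let $\gamma=1/(K+3)$, and choose an integer $k$ with $\beta\gamma(k+1)>1$.
We write $\xi=\xi_n$, and take $n$ large.
Constants may depend on $k$ and $O$, but not on $n$ or on the scale $r$ below.

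By Fubini's theorem we can choose $(a',b')$, depending on $n$, so that
\[
\int\abs{e^{i\xi\Td(a,a';b,b')}-1}\,da\,db\to0\,.
\]
Define continuous unimodular functions on $\Sigma$ by
\begin{align*}
g(a,b)&=\exp\bigl(i\xi[\zeta^u(a,b)-D(a',b)]\bigr)\,,\\
h(a,b)&=\exp\bigl(i\xi[\zeta^s(a,b)+D(a,b')-D(a',b')]\bigr)\,.
\end{align*}
Then $g/h=e^{i\xi\Td}$, so $\int\abs{g-h}\to0$.
On each leaf of $\Fu$ the function $g$ is a constant multiple of $e^{i\xi\zeta^u}$.
On each leaf of $\Fs$ the function $h$ is a constant multiple of $e^{i\xi\zeta^s}$.
By the weak type bound for the Hardy--Littlewood maximal function, there are points $z_n\in O$ at which the maximal function of $\abs{g-h}$ tends to $0$.

\medskip\noindent\emph{Step 0: Coordinates and the induction hypothesis.}
Choose affine coordinates $(x,y)$ centred at $z_n$, uniformly comparable to the given ones, whose axes are tangent to $\Fu$ and $\Fs$ at $z_n$.
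We relabel the nearby leaves as follows.
The leaf $L^u_b$ of $\Fu$ is the graph $y=\Gamma_b(x)$ with $\Gamma_b(0)=b$.
The leaf $L^s_a$ of $\Fs$ is the one through $(a,0)$.
From now on $(a,b)$ are the labels of the point $L^s_a\cap L^u_b$.
By~(A2), $da\,db$ is comparable to Lebesgue measure, $da$ is comparable to $dx$ on each $L^u_b$, and $db$ is comparable to $dy$ on each $L^s_a$.

We can choose $\epsilon=\epsilon_n\to0$ so that for all $0<r\le\xi^{-\gamma}$, with $\kappa=r^\beta$,
\begin{equation}\label{e:eps}
\avg_{\abs a,\abs b\le2r}\abs{g-h}\le\epsilon\qquad\text{and}\qquad\kappa+\xi\kappa^{k+1}\le\epsilon\,.
\end{equation}
Put $\eta=\epsilon^{1/4}$, and consider the following statement.
\begin{quote}
$(\mathrm H_r)$: There are a real polynomial $P(x,y)$, of degree at most $k$ in $x$ and at most $k$ in $y$, and sets $A_r\subset\{\abs a\le r\}$, $B_r\subset\{\abs b\le r\}$ of relative measure at least $1-\eta$, such that
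\begin{align*}
\abs{ge^{-iP}-1}&\le\eta\quad\text{if }\abs a\le r\text{ and }b\in B_r\,,\\
\abs{he^{-iP}-1}&\le\eta\quad\text{if }a\in A_r\text{ and }\abs b\le r\,.
\end{align*}
\end{quote}
By continuity and~\eqref{e:eps}, $(\mathrm H_r)$ holds with a constant $P$ when $r$ is small enough.
We will show that $(\mathrm H_r)$ implies $(\mathrm H_{2r})$ for all $r\le\xi^{-\gamma}$.

Assume $(\mathrm H_r)$, and divide $x,y,a,b$ by $r$.
The tangent planes of $\Fu$ are $\beta$-H\"older, its leaves are uniformly smooth, and $\beta\le1/2$.
So in the rescaled variables, for $\abs b\le2$ and $\abs x\le3$,
\begin{equation}\label{e:leaf}
\abs{\partial_x^j\Gamma_b}+\abs{\partial_x^j(\zeta^u|_{L^u_b})}\le C\kappa^j\,,\qquad1\le j\le k+1\,.
\end{equation}
The same holds for $\Fs$.
In particular $\abs{x-a}+\abs{y-b}\le C\kappa$ when $\abs a,\abs b\le2$.

\medskip\noindent\emph{Step 1: The phase is almost polynomial on every leaf.}
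Let $q_b(x)$ be the restriction of $\xi\zeta^u-P$ to $L^u_b$.
We claim that
\begin{equation}\label{e:almost}
\abs{\partial_x^{k+1}q_b}\le C\epsilon\qquad\text{for all }\abs b\le2\text{ and }\abs x\le3\,.
\end{equation}
Write $P=\sum P_{IJ}x^Iy^J$.
For $0\le i\le k$ let $s_i$ be the largest of the numbers $\abs{P_{IJ}}$ with $\abs I=i$, excluding the constant term.
Set
\[
E=\sum_{i=0}^k\kappa^{k+1-i}s_i\,.
\]
By~\eqref{e:leaf}, the derivatives of $x^I\Gamma_b(x)^J$ of order $j\ge\abs I$ are $O(\kappa^{j-\abs I})$.
Hence
\begin{equation}\label{e:top}
\abs{\partial_x^{k+1}q_b}\le CE+C\xi\kappa^{k+1}\le C(E+\epsilon)\,,
\end{equation}
and it suffices to prove that $E\le C\epsilon$.

If $b\in B_r$, then $q_b$ is continuous and $e^{iq_b}$ is within $\eta$ of a constant on $\abs x\le1/2$.
So $q_b$ oscillates by at most $1$ there.
The same holds for $\xi\zeta^s-P$ on $L^s_a$ when $a\in A_r$.
Any two points with labels in $A_r\times B_r$, and with $\abs a,\abs b\le1/4$, are joined by two such leaves.
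Therefore $P$ oscillates by at most $C\xi$ on a set whose measure is bounded below.
By~(A6),
\begin{equation}\label{e:crude}
s_i\le C\xi\qquad\text{for all }0\le i\le k\,.
\end{equation}

For $b\in B_r$, the oscillation bound and~\eqref{e:top} show that the derivatives of $q_b$ at $x=0$ of orders $1,\dots,k$ are at most $C(1+E)$.
Fix a multi-index $I$ with $\abs I=i\in[1,k]$, and apply $\partial_x^I$ to $P(x,\Gamma_b(x))$ at $x=0$.
Among the monomials of degree at least $i$ in $x$, only those of the form $x^Iy^J$ contribute.
So for all $b\in B_r$,
\[
\Bigl|\sum_JP_{IJ}b^J\Bigr|\le C\Bigl(1+E+\xi\kappa^i+\sum_{i'<i}\kappa^{i-i'}s_{i'}\Bigr)\,.
\]
By~(A6), the same bound holds for $s_i$.
Starting from $s_0\le C\xi$, induction on $i$ gives $s_i\le C(1+E+\xi\kappa^i)$.
Thus
\[
E\le C\kappa(1+E)+C\xi\kappa^{k+1}\,,
\]
and~\eqref{e:eps} yields $E\le C\epsilon$.
This proves~\eqref{e:almost}.
By symmetry, the same bound holds on the leaves $L^s_a$.

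\medskip\noindent\emph{Step 2: Extension to the larger box.}
By~\eqref{e:almost}, $q_b$ is within $C\epsilon$ of a polynomial of degree $k$ in $x$.
So~(A7) gives, on every leaf $L^u_b$ with $\abs b\le2$,
\begin{equation}\label{e:extend}
\sup_{\abs a\le2}\abs{ge^{-iP}-1}\le C\avg_{\abs a\le1}\abs{ge^{-iP}-1}+C\epsilon\,.
\end{equation}
The same holds for $h$ on every leaf $L^s_a$ with $\abs a\le2$.
In particular $\abs{ge^{-iP}-1}\le C\eta$ whenever $\abs a\le2$ and $b\in B_r$.

Let $N^s$ be the set of $\abs a\le2$ for which the average of $\abs{g-h}$ over $\abs b\le2$ exceeds $\eta$.
Define $N^u$ symmetrically.
By~\eqref{e:eps}, both sets have measure at most $C\epsilon/\eta=C\eta^3$.
If $a\notin N^s$, then the average of $\abs{he^{-iP}-1}$ over $\abs b\le1$ is at most $C\eta$.
Using~\eqref{e:extend} for $h$, and then exchanging the roles of the two foliations, we find that on the box $\abs a,\abs b\le2$,
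\begin{equation}\label{e:near}
\abs{he^{-iP}-1}\le C\eta\ \text{ if }a\notin N^s\,,\qquad\abs{ge^{-iP}-1}\le C\eta\ \text{ if }b\notin N^u\,.
\end{equation}
The error has grown from $\eta$ to $C\eta$.
We now recover this loss by changing $P$.

\medskip\noindent\emph{Step 3: Refitting the polynomial.}
On the box $\abs a,\abs b\le2$, let $G(a,b)$ be the principal argument of $ge^{-iP}$ if $b\notin N^u$, and $0$ otherwise.
Let $H(a,b)$ be the principal argument of $he^{-iP}$ if $a\notin N^s$, and $0$ otherwise.
By~\eqref{e:near} we have $\abs G,\abs H\le1$, and $\abs{G-H}\le C\abs{g-h}$ when $a\notin N^s$ and $b\notin N^u$.
Hence
\[
\norm{G-H}_{L^1}\le C\eta^3\,.
\]

Let $\Pi_a$ and $\Pi_b$ be the orthogonal projections onto polynomials of degree at most $k$, in the variable $a$ and the variable $b$ respectively, on the ball of radius~$2$.
They commute, and they are bounded on $L^1$ and $L^\infty$.
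For $b\notin N^u$, the function $G(\cdot,b)$ differs from $q_b$ by a constant.
So by~\eqref{e:almost} it is within $C\epsilon$ of a polynomial in $x$, whose coefficients are bounded because $G$ is.
Since $\abs{x-a}\le C\epsilon$, it is also within $C\epsilon$ of the same polynomial in $a$.
Thus, everywhere on the box,
\[
\abs{G-\Pi_aG}\le C\epsilon\qquad\text{and similarly}\qquad\abs{H-\Pi_bH}\le C\epsilon\,.
\]
The polynomial $R=\Pi_a\Pi_bH$ has bounded coefficients, and
\[
\norm{\Pi_aG-R}_{L^1}\le\norm{\Pi_a(G-H)}_{L^1}+\norm{\Pi_a(H-\Pi_bH)}_{L^1}\le C\eta^3\,.
\]
By the triangle inequality, $\norm{\Pi_bH-R}_{L^1}\le C\eta^3$ as well.

For fixed $b$, the function $\Pi_aG-R$ is a polynomial in $a$, so its supremum is bounded by a constant times its average.
By Chebyshev's inequality, this supremum is at most $\eta/2$ for all $b$ outside a set of measure $C\eta^2$.
The same holds for $\Pi_bH-R$, with $a$ and $b$ exchanged.
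Finally, $\abs{R(a,b)-R(x,y)}\le C\epsilon$.
Since $\eta$ is small, the polynomial $P(x,y)+R(x,y)$ satisfies $(\mathrm H_{2r})$.

\medskip\noindent\emph{Step 4: Conclusion.}
By induction, $(\mathrm H_r)$ holds for $r=\xi^{-\gamma}$, and Step~1 applies at this scale too.
For $b\in B_r$, the oscillation bound on $q_b$ and~\eqref{e:almost} give $\abs{\nabla q_b}\le C$ on $\abs x\le1/2$.
The same holds on $L^s_a$ for $a\in A_r$.

Return to the original units, and let $\vartheta_n=-P/\xi$.
Recall that $\omega=-d\zeta^u$ along $\Fu$ and $\omega=-d\zeta^s$ along $\Fs$.
So at all points of a ball $B(z_n,cr)$ whose labels lie in $A_r\times B_r$,
\[
\abs{\omega-d\vartheta_n}\le\frac C{\xi r}=Cr^{K+2}\le(cr)^K\,.
\]
The remaining points of this ball have relative measure at most $C\eta$, which tends to $0$.
By~\eqref{e:crude} we also have $\abs{\nabla^j\vartheta_n}\le C_jr^{-j}$ on the ball.
Thus $\omega$ is $K$-approximable, with $r_n=cr$.
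\end{proof}

\subsection{Rigidity.}

\begin{proof}[Proof of Lemma~\ref{l:rigid}]
We show that $\alpha$ is $C^1$, and then that it is closed.

\medskip\noindent\emph{Step 1: A contraction estimate.}
Choose $t_0$ so that $\varphi_{-t}$ contracts $E^u$ by a factor of at least $3$ for all $t\ge t_0$, and let $f=\varphi_{t_0}$.
Fix a small $\rho>0$, and let $W(p)$ be the ball of radius $\rho$ about $p$ in its strong unstable leaf.
For a section $\sigma$ of $T^*M$ over $W(p)$, let $\norm\sigma_{j,p}$ be the largest $L^\infty$ norm of its derivatives along the leaf of order at most $j$.
We allow sections in $W^{j,\infty}$.

Let $\Phi\sigma=(f^{-1})^*\sigma$.
This is defined on $W(fp)$, and $\Phi\alpha=\alpha$.
Fix $j\ge3$ with $3^{-j}\norm{Df^{-1}}_{L^\infty}\le1/4$.
By the chain rule,
\[
\norm{\Phi\sigma}_{j,fp}\le\tfrac14\norm\sigma_{j,p}+C\norm\sigma_{j-1,p}\,.
\]
Interpolating the last term, we get
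\begin{equation}\label{e:LY}
\norm{\Phi\sigma}_{j,fp}\le\tfrac13\norm\sigma_{j,p}+C\norm\sigma_{0,p}\,.
\end{equation}

We also need a maximal inequality for the sets $\mathcal B_l(p)=f^{-l}W(f^lp)$.
Suppose $l'\ge l$ and $\mathcal B_{l'}(p')$ meets $\mathcal B_l(p)$.
Then $f^l\mathcal B_{l'}(p')$ lies in the leaf ball of radius $3\rho$ about $f^lp$.
By~(A3), the preimage of this ball under $f^l$ has leaf volume at most $C\abs{\mathcal B_l(p)}$.
So the Vitali covering argument shows that, for any subset $N$ of a leaf and any $\delta>0$,
\begin{equation}\label{e:max}
\bigl|\{p:\abs{N\cap\mathcal B_l(p)}>\delta\abs{\mathcal B_l(p)}\text{ for some }l\ge0\}\bigr|\le\frac{C\abs N}\delta\,.
\end{equation}

\medskip\noindent\emph{Step 2: $\alpha$ is regular on one leaf.}
Assume that $\omega$ is $K$-approximable, with $K$ to be chosen.
Write $r=r_n$, and let $o(1)$ refer to the limit $n\to\infty$.
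By~(A2) and Fubini's theorem, $B_n$ contains a ball of radius $cr$ in a leaf of $\Fu$ on which the exceptional set has relative measure $o(1)$.
Lift it to a strong unstable leaf, and consider the form $\sigma=dt+d\vartheta_n$ along the lift.
We obtain a leaf ball $W'$, of radius comparable to $r$, and a set $N\subset W'$ with $\abs N=o(\abs{W'})$, such that
\[
\abs{\sigma-\alpha}\le Cr^K\quad\text{on }W'\setminus N\,.
\]
The first $j$ derivatives of $\sigma$ along $W'$ are at most $C_Kr^{-j-1}$.
By~\eqref{e:max} there is a point $p$ in the middle half of $W'$ such that $N$ has relative measure $o(1)$ in $\mathcal B_l(p)$, uniformly in $l$.

The set $\mathcal B_l(p)$ has radius at most $3^{-l}\rho$.
So it lies in $W'$ for all $l\ge l_0$, where $l_0\le C\ln(1/r)$.
For these $l$ let $\sigma_l=\Phi^l\sigma$, which is a section over $W(f^lp)$.
Each application of $\Phi$ increases the first $j$ derivatives by at most a fixed factor.
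Hence
\[
\norm{\sigma_{l_0}}_{j,f^{l_0}p}\le C_Kr^{-C_1}\,,
\]
where $C_1$ depends only on $X$.
Let $l_1=l_0+\lceil(C_1+1)\log_2(1/r)\rceil$.
Then $\norm{Df^{-1}}_{L^\infty}^{l_1}\le r^{-C_2}$ for small $r$, where $C_2$ also depends only on $X$.
We choose $K=C_2+2$.

For $l_0\le l\le l_1$ we then have $\abs{\sigma_l-\alpha}\le r$ on $f^l(\mathcal B_l(p)\setminus N)$.
By~(A3), this set has relative measure $1-o(1)$ in $W(f^lp)$, and so it is $o(1)$-dense there.
Consequently
\[
\norm{\sigma_l}_{0,f^lp}\le C+o(1)\norm{\sigma_l}_{j,f^lp}\,.
\]
For large $n$, \eqref{e:LY} now gives
\[
\norm{\sigma_{l+1}}_{j,f^{l+1}p}\le\tfrac12\norm{\sigma_l}_{j,f^lp}+C\,.
\]
Iterating from $l_0$ to $l_1$, we conclude that $\norm{\sigma_{l_1}}_{j,f^{l_1}p}\le C$.

Since $\alpha$ is uniformly continuous, it follows that $\abs{\sigma_{l_1}-\alpha}=o(1)$ on all of $W(f^{l_1}p)$.
Along a subsequence the points $f^{l_1}p$ converge to a point $p_*$.
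By~(A1) and the Arzel\`a--Ascoli theorem, $\norm\alpha_{j,p_*}<\infty$.

\medskip\noindent\emph{Step 3: $\alpha$ is $C^1$.}
By~(A4), there is a point $p$ in the interior of $W(p_*)$ whose forward orbit is dense.
For large $l$ we have $\mathcal B_l(p)\subset W(p_*)$, so $\norm\alpha_{j,f^lp}$ is finite.
Now apply~\eqref{e:LY} to $\alpha$, which is bounded and invariant.
This shows that $\norm\alpha_{j,f^lp}\le C$ for all large $l$, and hence that $\norm\alpha_{j,\varphi_tp}\le C$ for all large $t$.
By density and~(A1), the same bound holds at every point of $M$.

Reversing time, and increasing $K$ if necessary, we get the same conclusion on strong stable leaves.
So on any product transversal, the restriction of $\alpha$ is uniformly $C^2$ along the leaves of both $\Fu$ and $\Fs$.
By Journ\'e's theorem~(A5), it is $C^{1,1/2}$.
Since $\alpha$ is invariant under the flow, $\alpha\in C^{1,1/2}(M)$.

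\medskip\noindent\emph{Step 4: $\alpha$ is closed.}
Fix an open set $O\Subset\Sigma$, with balls $B_n$ and polynomials $\vartheta_n$ as in the definition.
Let $\omega_n$ be the first order Taylor polynomial of $\omega$ at $z_n$.
Then $\abs{\omega_n-d\vartheta_n}\le Cr_n^{3/2}$ on at least half of $B_n$.
This difference is a polynomial of bounded degree, so by~(A6) its first derivatives are at most $Cr_n^{1/2}$ on $B_n$.
Taking the exterior derivative gives $\abs{d\omega(z_n)}\le Cr_n^{1/2}$.

Hence $d\omega$ vanishes at some point of $\overline O$.
As $O$ was arbitrary, $d\omega=0$ on $\Sigma$.
The zero set of $d\alpha$ is therefore closed, invariant, and has nonempty interior.
By~(A4) it is all of $M$.
Since $\Td$ is the integral of $\alpha$ around a small loop, it vanishes on every product transversal.
\end{proof}

\appendix
\section{Facts about Anosov Flows and Polynomials}\label{s:facts}

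The following properties of a $C^\infty$ volume preserving Anosov flow are classical; see~\cite{Anosov,LMM,FH}.
Each of them also holds with time reversed.

\begin{enumerate}
\item[(A1)]
The bundles $E^s$ and $E^u$ are H\"older continuous.
They are tangent to the strong foliations, and $E^s\oplus\R X$ and $E^u\oplus\R X$ are tangent to the weak foliations.
All leaves are $C^\infty$, and local leaves depend continuously on the base point in the $C^\infty$ topology.

\item[(A2)]
The weak foliations are absolutely continuous.
Their local holonomies, between uniformly smooth and uniformly transverse submanifolds, have Jacobians bounded above and below.
The conditional measures of the volume on local weak stable leaves have positive densities, whose logarithms are uniformly $C^1$ along the leaves.
Consequently, if $V$ is a bounded vector field that is tangent to these leaves and uniformly $C^1$ along them, then $\int V\phi=-\int\phi\dv V$ for all $\phi\in C^1(M)$.
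Here $\dv V$ is the leafwise Riemannian divergence plus a term bounded by $C\abs V$.

\item[(A3)]
On a strong unstable leaf ball of bounded radius, the Jacobian of $\varphi_{-t}$ along the leaf varies by at most a constant factor, uniformly in $t\ge0$.

\item[(A4)]
The flow is ergodic, so almost every forward orbit is dense.
The weak stable leaves through an open subset of a strong unstable leaf fill an open subset of $M$.
Hence every open subset of a strong unstable leaf contains a point with dense forward orbit.
\end{enumerate}

We also use three facts from analysis.

\begin{enumerate}
\item[(A5)]
(Journ\'e~\cite{Journe}.)
Consider two continuous, transverse foliations of complementary dimensions with uniformly smooth leaves.
A function that is uniformly $C^{1,1/2}$ along the leaves of both is locally $C^{1,1/2}$.

\item[(A6)]
(Remez inequality.)
Suppose a polynomial of degree at most $k$ is bounded by $1$ on a subset of a fixed ball with measure at least $c$.
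Then its coefficients are bounded by a constant depending only on $k$, $c$ and the ball.

\item[(A7)]
For every real polynomial $q$ on $\R^n$ of degree at most $k$,
\[
\sup_{\abs x\le3}\abs{e^{iq}-1}\le C_{k,n}\int_{\abs x\le1/2}\abs{e^{iq}-1}\,dx\,.
\]
\end{enumerate}

\begin{proof}[Proof of (A7)]
If the inequality fails, there are polynomials $q_l$ for which the ratio of the left side to the integral tends to infinity.
The left side is at most $2$, so the integrals tend to $0$.
The van der Corput estimate~\cite[Proposition 2.1]{SW} states that
\[
\Bigl|\int_{\abs x\le1/2}e^{iq}\,dx\Bigr|\le C\mu^{-1/k}\,,
\]
where $\mu$ is the sum of the moduli of the nonconstant coefficients of $q$.
So the nonconstant coefficients of $q_l$ are bounded.
After subtracting multiples of $2\pi$ and passing to a subsequence, $q_l$ converges to a polynomial $q$ with $e^{iq}\equiv1$, and we may assume that $q=0$.
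For large $l$ both sides are then comparable to norms of $q_l$.
All norms on this finite dimensional space are equivalent, which is a contradiction.
\end{proof}

\end{document}
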